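\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\ve}{\varepsilon}
\newcommand{\Psc}{\Phi_{\rm sc}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\capa}{\operatorname{cap}}
\renewcommand{\Re}{\operatorname{Re}}

\title[The universal spectrum of harmonic measure]{Hausdorff measure and the universal spectrum of harmonic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Binder, Makarov and Smirnov stated the conjecture that, for $\alpha\geq1$, the universal dimension spectrum of harmonic measure for arbitrary plane domains equals the spectrum $\Psc(\alpha)$ for simply connected ones. We prove it in the stronger form
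$$H^{\Psc(\alpha)}\bigl(\{x:\ \omega(D(x,r))\geq r^\alpha\mbox{ for arbitrarily small }r\}\bigr)\leq C(\alpha),$$
where $\omega$ is the harmonic measure at infinity of any domain whose boundary has diameter one. The same method bounds the integral means of bounded univalent functions at the universal exponent itself.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\hat\C$ be a domain with nonpolar boundary, and let $\omega$ be its harmonic measure. The \emph{lower pointwise dimension} of $\omega$ at $x\in\partial\Omega$ is
$$\alpha_\omega(x)=\liminf_{r\to0}\frac{\log\omega(D(x,r))}{\log r}.$$
It does not depend on the pole and is invariant under M\"obius transformations, so the pole may be placed at infinity. The \emph{universal dimension spectrum} is the function
$$\Phi(\alpha)=\sup_\Omega\,\dim_H\{x\in\partial\Omega:\ \alpha_\omega(x)\leq\alpha\}.$$
If only simply connected domains are admitted, the supremum is denoted by $\Psc(\alpha)$.

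In the simply connected case $\omega$ has dimension one, by Makarov's theorem \cite{Mak85}, and the whole function $\Psc$ is determined by the integral means of conformal maps \cite{Mak99}. This gives, for instance,
\begin{equation}\label{eq:known}
\Psc(\alpha)\leq\alpha-c(\alpha-1)^2\quad(1\leq\alpha\leq2),\qquad
\Psc(\alpha)\leq 2-\frac c\alpha\quad(\alpha\geq1),
\end{equation}
see \cite{Mak99,JM95}. The integral means have received new attention with the proof of Brennan's conjecture \cite{Ope26}; see also \cite{BIPS26}.

For general domains there is no Riemann map, and less is known. Jones and Wolff \cite{JW88} showed that $\omega$ is carried by a set of dimension at most one, and Wolff \cite{Wol93} improved this to $\sigma$-finite length. The conjecture that
\begin{equation}\label{eq:conj}
\Phi(\alpha)=\Psc(\alpha)\qquad\mbox{for all }\alpha\geq1
\end{equation}
is the subject of the paper \cite{BMS03} by Binder, Makarov and Smirnov, who established it within the class of domains bounded by polynomial Julia sets. A reduction of the general case to that class was announced by Binder and Jones (see \cite{BS05}), but to our knowledge no proof has appeared. Some restriction on $\alpha$ is needed: by Beurling's estimate $\alpha_\omega\geq1/2$ for simply connected domains, and this fails for complements of thin Cantor sets.

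We prove \eqref{eq:conj}, together with a uniform bound for the Hausdorff measure in the critical dimension. The bound does not follow from \eqref{eq:conj}, and we do not know of an earlier proof of it even for simply connected domains.

\begin{theorem}\label{thm:main}
Let $\Omega$ be a domain containing $\infty$, with nonpolar boundary of diameter one, and let $\omega$ be its harmonic measure with pole at $\infty$. For $\alpha\geq1$, let $E_\alpha$ be the set of $x\in\partial\Omega$ such that $\omega(D(x,r))\geq r^\alpha$ for arbitrarily small $r$. Then
$$H^{\Psc(\alpha)}(E_\alpha)\leq C(\alpha).$$
In particular, $\Phi(\alpha)=\Psc(\alpha)$ for all $\alpha\geq1$.
\end{theorem}

Thus every upper bound for $\Psc$ on $[1,\infty)$ is valid for all plane domains. The first inequality in \eqref{eq:known}, for example, becomes a quantitative form of the Jones--Wolff theorem.

The aim of passing from dimension to measure comes from the work of Prause, Tolsa and Uriarte-Tuero on quasicircles \cite{PTU12}. They split a deformation along a family of squares. One part is ``conformal inside'' the family, and for it the holomorphic motion arguments of Astala \cite{Ast94} and Smirnov \cite{Smi10} control the sums $\sum(|f'(z_j)|r_j)^t$. The other part acts only on the family and costs only a constant, which allows them to reach the critical Hausdorff measure. We split the passage from a general domain to a simply connected one in a loosely similar way. The local part is a rearrangement of $\omega$ inside each disk of a covering, which creates what we call a cell. It takes the place of the weighted estimate for the Beurling transform in \cite{PTU12}, which we do not need. The global part is a quasiconformal deformation, conformal inside the cells, which brings all of them to the level of a connected lemniscate.

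Section 2 collects the estimates for simply connected domains. Section 3 treats the conformal inside deformation. It is a version of the wringing of Branner and Hubbard \cite{BH88}. The idea of reaching a connected set through the maximum principle is taken from \cite{BMS03}, and appears for lemniscates in \cite{EH99}. What is new is that the cells may have arbitrary masses and lie at arbitrary levels, so that no dynamics is required. In Section 4 we remove the loss in the exponent by gluing configurations of cells into each other, in the spirit of the fractal approximation of \cite{CJ92,Mak99}. We then carry out the local step, which is related to the disk construction of \cite{JW88}, and prove Theorem \ref{thm:main}.

\medskip

Section 5 contains a consequence for conformal maps. If $\phi:\D\to\D$ is univalent and $B(t)$ is the universal integral means spectrum, then
$$\int_0^{2\pi}|\phi'(re^{i\theta})|^t\,d\theta\leq C(1-r)^{-B(t)},\qquad 0\leq t\leq2,$$
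with an absolute constant and with no $\ve$ in the exponent (Theorem \ref{thm:means}).

\medskip

We write $D(x,r)$ for an open disk, $\D=D(0,1)$, and $\lambda\Delta=D(x,\lambda r)$ if $\Delta=D(x,r)$. Hausdorff measure and content are denoted by $H^s$ and $H^s_\infty$, and area by $dA$. The Riesz measure of a subharmonic function is normalized so that $\log|z|$ has mass one. The letters $c,C$ stand for positive constants whose values may vary; $X\lesssim Y$ means $X\leq CY$, and $X\approx Y$ means $X\lesssim Y\lesssim X$. For the classical facts on conformal maps and potentials that we use, see \cite{GM05,Pom92,Ran95}.

\section{Makarov's theorem on the simply connected spectrum}

For $\phi$ holomorphic in $\D$ put $I_t(\phi,r)=\int_0^{2\pi}|\phi'(re^{i\theta})|^t\,d\theta$.

\begin{defn}
The \emph{universal integral means spectrum} is
$$B(t)=\sup_\phi\ \limsup_{r\to1}\frac{\log I_t(\phi,r)}{|\log(1-r)|},$$
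where $\phi$ ranges over the bounded univalent functions in $\D$. We set
$$\Pi(t)=B(t)-t+1.$$
\end{defn}

The function $B$ is finite and convex on the real line, hence continuous. For $t\geq0$ we have $B(t)\leq t$ by the Schwarz--Pick lemma, and $B(t)\geq\max(0,t-1)$ by the examples $z$ and $(1-z)^\kappa$, $\kappa\to0$. Therefore
\begin{equation}\label{eq:Pi}
0\leq\Pi(t)\leq1,\qquad t+\Pi(t)\geq1,\qquad\Pi(0)=1.
\end{equation}

\begin{theorem}[\cite{Mak99}; see also \cite{BMS03,BS05}]\label{thm:makarov}
For every $\alpha\geq1$,
$$\Psc(\alpha)=\min_{0\leq t\leq2}\bigl(t+\alpha\,\Pi(t)\bigr).$$
\end{theorem}

This theorem serves only to identify the exponent in Theorem \ref{thm:main}. Our upper bounds are derived directly from the definition of $B(t)$. That definition refers to one function at a time, so we first make it uniform. Statements of this kind go back to \cite{CJ92,Mak99}, and root transforms are used for a related purpose in \cite{BS10}.

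\begin{lemma}\label{lem:uniform}
Let $0<t\leq2$ and $\ve,\kappa>0$. If $\phi:\D\to\D$ is univalent, $\phi(0)=0$ and $|\phi'(0)|\geq\kappa$, then
$$I_t(\phi,r)\leq C(t,\ve,\kappa)\,(1-r)^{-B(t)-\ve},\qquad 0<r<1.$$
\end{lemma}

\begin{proof}
Let $X$ consist of the univalent self-maps of $\D$ fixing $0$, together with the zero function. It is a compact metric space under locally uniform convergence, and it is the union of the closed sets
$$X_n=\{\phi\in X:\ I_t(\phi,r)\leq n(1-r)^{-B(t)-\ve}\mbox{ for all }r\}.$$
By Baire's theorem some $X_n$ has an interior point $\phi_0$. We may assume that $\inf_\D|\phi_0'|>0$, after replacing $\phi_0$ by $\phi_0(\lambda z)$ with $\lambda<1$ close to $1$, or by a small multiple of $z$ if $\phi_0=0$.

Let $\phi$ be as in the statement, rotated so that $\phi'(0)>0$, and put $q(z)=\phi(z)/z$. Then $\kappa/4\leq|q|\leq1$, by Koebe's theorem and the Schwarz lemma. Hence the root transforms $\phi_N(z)=z\,q(z^N)^{1/N}$, which belong to $X$, converge to the identity as $N\to\infty$, uniformly with respect to $\phi$. So $\phi_0\circ\phi_N\in X_n$ for some $N$ independent of $\phi$. Differentiating $\phi_N(z)^N=\phi(z^N)$ and using $|\phi_N(z)|\leq|z|$, we get $|\phi_N'(z)|\geq|\phi'(z^N)|$. Thus
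$$I_t(\phi,r^N)\lesssim I_t(\phi_0\circ\phi_N,r)\leq n(1-r)^{-B(t)-\ve},$$
and the lemma follows since $1-r^N\leq N(1-r)$.
\end{proof}

We will use this bound in the following geometric form.

\begin{lemma}\label{lem:sc}
Let $0<t\leq2$ and $p>\Pi(t)$. Let $K\subset\C$ be a closed Jordan domain with $1\leq\capa K\leq3$, and let $g$ be the Green function of $\hat\C\setminus K$ with pole at $\infty$, extended by zero to $K$. Suppose that the disks $D(w_j,\rho_j/4)\subset K$ are pairwise disjoint and that
$$\max_{|w-w_j|\leq3\rho_j}g(w)\geq\frac{m_j}2,\qquad 0<m_j\leq1.$$
Then $\sum_j\rho_j^t\,m_j^p\leq C(t,p)$.
\end{lemma}

\begin{proof}
Fix $0<\ve<p-\Pi(t)$ and write $d(w)=\dist(w,K)$. We first show that
\begin{equation}\label{eq:whitney}
\int_{\{\delta<g\leq5\}}d^{\,t-2}\,dA\lesssim\delta^{-\Pi(t)-\ve},\qquad0<\delta\leq1/2.
\end{equation}
Let $\psi$ map $\{|z|>1\}$ conformally onto $\C\setminus K$, with $\psi(\infty)=\infty$. Then $g(\psi(z))=\log|z|$, and $d(\psi(z))\approx(|z|-1)|\psi'(z)|$ by Koebe's theorem. So the integral is comparable to
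$$\int_{e^\delta<|z|\leq e^5}(|z|-1)^{t-2}\,|\psi'(z)|^t\,dA.$$
By rotation it is enough to estimate the part with $\Re z\geq0$. Let $T$ be a fixed conformal map of $\D$ onto $\{1<|z|<e^6,\ |\arg z|<3\pi/4\}$ with $T(0)=2$. The function $\phi=c\,(\psi\circ T-\psi(2))$ satisfies the assumptions of Lemma \ref{lem:uniform}, with absolute $c$ and $\kappa$. By reflection, $|(T^{-1})'(z)|\approx1$ and $1-|T^{-1}(z)|\approx|z|-1$ on the region of integration. Hence our integral is at most a constant times
$$\int_0^{1-c\delta}(1-r)^{t-2}I_t(\phi,r)\,dr\lesssim\int_{c\delta}^1x^{-1-\Pi(t)-\ve}\,dx,$$
which gives \eqref{eq:whitney}.

Note that $\diam K\leq12$, $\rho_j\leq12$ and $g\leq\log(d+12)$. In particular $g\leq5$ on $D(w_j,6\rho_j)$. Fix $\delta\leq1/2$, and let $L\geq4$ be the least integer with $2^L\delta>5$. Consider an index $j$ with $m_j\geq2\delta$, and let $M_k$ be the maximum of $g$ on the closed disk of center $w_j$ and radius $(3+k/L)\rho_j$. Since $M_0\geq\delta$ and $M_L\leq5$, we have $M_{k+1}\leq2M_k$ for some $k<L$. Choose a point $\zeta_j$ of the $k$-th disk where $g=M_k$. Then
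$$g(\zeta_j)\geq\delta,\qquad g\leq2g(\zeta_j)\ \mbox{ on }D(\zeta_j,\rho_j/L).$$
The continuum $K$ is not contained in the last disk, because $\diam K\geq\rho_j/2$. Beurling's projection theorem therefore gives $g(\zeta_j)\lesssim(Ld(\zeta_j)/\rho_j)^{1/2}g(\zeta_j)$, and so
$$c\rho_j/L\leq d(\zeta_j)\leq4\rho_j.$$

Put $\Delta_j=D(\zeta_j,d(\zeta_j)/2)\subset D(w_j,6\rho_j)$. On $\Delta_j$ we have $\delta/4<g\leq5$, by Harnack's inequality, and
$$\rho_j^t\lesssim L^2\int_{\Delta_j}d^{\,t-2}\,dA.$$
If $w\in\Delta_j$, then $D(w_j,\rho_j/4)$ has radius at least $d(w)/24$ and lies in $D(w,CLd(w))$. Comparing areas, we see that $w$ belongs to at most $CL^2$ of the disks $\Delta_j$. By \eqref{eq:whitney},
$$\sum_{j:\,m_j\geq2\delta}\rho_j^t\lesssim\Bigl(\log\frac1\delta\Bigr)^4\delta^{-\Pi(t)-\ve}.$$
It remains to multiply by $\delta^p$ and sum over $\delta=2^{-n}$, $n\geq1$.
\end{proof}

\section{Estimates for the ``conformal inside'' deformation}

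\subsection{Potentials and their cells}

By a \emph{potential} we mean a function
$$u(z)=\int\log|z-y|\,d\nu(y),$$
where $\nu$ is a probability measure on $\overline\D$. Equivalently, $u$ is subharmonic in $\C$, harmonic outside $\overline\D$, and $u(z)=\log|z|+o(1)$ at infinity.

\begin{defn}
A simply connected domain $U\subset\D$ is a \emph{cell} of the potential $u$ if
$$u=h+m\log|\chi|\quad\mbox{in }U$$
for some conformal map $\chi$ of $U$ onto $\D$ and some real numbers $h$ and $m>0$. We call $a=\chi^{-1}(0)$ the \emph{center}, $h$ the \emph{level}, $m$ the \emph{mass} and $\rho=1/|\chi'(a)|$ the \emph{radius} of the cell.
\end{defn}

The restriction of $\nu$ to a cell is the point mass $m\delta_a$. Since $u\leq\log2$ on $\overline\D$, all levels are at most $\log2$. We define
$$S(t,p)=\sup\sum_j\rho_j^t\,m_j^p,$$
where the supremum runs over all potentials and all finite families of pairwise disjoint cells $U_j$, with radii $\rho_j$ and masses $m_j$. The aim of this section is the next result.

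\begin{proposition}\label{prop:finite}
If $0<t\leq2$ and $p>\Pi(t)$, then $S(t,p)<\infty$.
\end{proposition}

It suffices to bound the sums under the following additional assumptions:
\begin{itemize}
\item[(a)] $\nu=\sum_i\nu_i\delta_{z_i}$ is a finite sum, with distinct points $z_i$ and $\nu_i>0$;
\item[(b)] the cells have disjoint closures and are bounded by analytic Jordan curves which avoid the points $z_i$.
\end{itemize}
Indeed, keep the atoms at the centers $a_j$, and approximate the rest of $\nu$ weakly by finitely supported measures of the same mass on the compact set $\overline\D\setminus\bigcup_jU_j$. For the resulting potentials $u_n$, the difference $u_n-u$ is harmonic in $U_j$ and tends to zero locally uniformly there. Hence $u_n=h_j+m_j\log|\chi_je^{k_{j,n}}|$ in $U_j$, with holomorphic functions $k_{j,n}\to0$. For large $n$, the function $\chi_je^{k_{j,n}}$ is univalent on $\{|\chi_j|<3/4\}$ and maps this set onto a neighborhood of $\overline{D(0,1/2)}$. The preimages of $D(0,1/2)$ are cells of $u_n$ which satisfy (b). Their masses are $m_j$, and their radii tend to $\rho_j/2$.

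We assume (a) and (b) for the rest of the section.

\subsection{The deformation}

Let $V=h_j$ on each $U_j$, and $V=u$ elsewhere. This function is locally Lipschitz away from the points $z_i$. For $\tau\in\C$ with $\sigma=\Re\tau>0$, put
$$\mu_\tau=\frac{\tau-1}{\tau+1}\,\frac{\bar\partial u}{\partial u}\quad\mbox{outside }\bigcup_jU_j,\qquad\mu_\tau=0\quad\mbox{on }\bigcup_jU_j.$$
This makes sense almost everywhere, as $\partial u$ is a nonzero rational function, and $\|\mu_\tau\|_\infty<1$. Let $F_\tau$ be the quasiconformal map of $\C$ with dilatation $\mu_\tau$ which fixes $0$ and $1$. It is conformal in the cells, $F_1$ is the identity, and $F_\tau(z)$ is holomorphic in $\tau$ by the Ahlfors--Bers theorem (see \cite[Chapter 5]{AIM09}).

\begin{lemma}\label{lem:deform}
There is a real harmonic function $b$ on $\{\Re\tau>0\}$, with $b(1)=0$, such that the map $f_\tau=e^{b(\tau)}F_\tau$ and the function
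$$u_\tau(w)=\sum_i\nu_i\log|w-f_\tau(z_i)|$$
satisfy
\begin{equation}\label{eq:deform}
u_\tau\circ f_\tau=u+(\sigma-1)V.
\end{equation}
\end{lemma}

\begin{proof}
Near any point other than the $z_i$, write $u=\Re W$ with $W$ holomorphic, and put $W_\tau=W+(\tau-1)V$. In the cells $W_\tau$ is holomorphic. Outside their closures,
$$\partial W_\tau=(\tau+1)\,\partial u,\qquad\bar\partial W_\tau=(\tau-1)\,\bar\partial u.$$
Thus $W_\tau$ is a locally Lipschitz solution of the Beltrami equation with coefficient $\mu_\tau$. By Stoilow factorization \cite[Theorem 5.5.1]{AIM09}, $W_\tau\circ F_\tau^{-1}$ is holomorphic. Its real part
$$v=(u+(\sigma-1)V)\circ F_\tau^{-1}$$
is therefore harmonic off the points $F_\tau(z_i)$. It tends to $-\infty$ at these points and to $+\infty$ at infinity, because $\sigma>0$.

Since $V$ is single-valued and $F_\tau$ preserves orientation, the conjugate function of $v$ increases by $2\pi\nu_i$ around $F_\tau(z_i)$. By B\^ocher's theorem,
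$$v(w)-\sum_i\nu_i\log|w-F_\tau(z_i)|$$
extends harmonically to $\C$. Near infinity it is at least $-2\log|w|$, so it is a constant, which we call $b(\tau)$. Taking $w=F_\tau(2)$, we find
$$b(\tau)=\sigma u(2)-\sum_i\nu_i\log|F_\tau(2)-F_\tau(z_i)|.$$
Hence $b$ is harmonic and $b(1)=0$. Finally, \eqref{eq:deform} holds because $\sum_i\nu_i=1$.
\end{proof}

\subsection{Reduction to a connected set}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
Put $w_j=f_\tau(a_j)$ and $\rho_j(\tau)=|f_\tau'(a_j)|\,\rho_j$. By Cauchy's formula $F_\tau'(a_j)$ is holomorphic in $\tau$, and it has no zeros. So $\log\rho_j(\tau)$ is harmonic, and
$$\Psi(\tau)=\sum_j\bigl(\rho_j(\tau)\,e^{-\sigma h_j}\bigr)^t\,m_j^p$$
is continuous and subharmonic in the right half-plane.

By \eqref{eq:deform}, on $f_\tau(U_j)$ we have
\begin{equation}\label{eq:newcell}
u_\tau=\sigma h_j+m_j\log|\chi_j\circ f_\tau^{-1}|.
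\end{equation}
Together with Koebe's theorem, this gives
\begin{equation}\label{eq:koebe}
D(w_j,\rho_j(\tau)/4)\subset f_\tau(U_j)\subset\{u_\tau<\sigma h_j\}.
\end{equation}
The mean of $u_\tau$ over any circle of radius $R$ is at least $\log R$. Hence $\rho_j(\tau)\leq4e^{\sigma h_j}$, and $\Psi$ is bounded. By the Phragm\'en--Lindel\"of principle, for every $0<\sigma<1$,
\begin{equation}\label{eq:PL}
2^{-t}\sum_j\rho_j^t\,m_j^p\leq\Psi(1)\leq\sup_{\Re\tau=\sigma}\Psi(\tau).
\end{equation}

Choose $\sigma$ so small that
$$\sigma(\log3-h_j)\leq m_j/2\quad\mbox{and}\quad e^{-t\sigma h_j}\leq2\qquad\mbox{for all }j,$$
and let $\Re\tau=\sigma$. The set $\{u\leq\log3\}$ contains $D(0,2)$, and $u$ is strictly increasing along rays outside $\overline\D$. So this set is a closed Jordan domain. By \eqref{eq:deform}, its image under $f_\tau$ is
$$K=\{u_\tau\leq\sigma\log3\}.$$
Thus $K$ is a closed Jordan domain of capacity $3^\sigma$, and the Green function of its complement is $g=\max(u_\tau-\sigma\log3,0)$. The disks in \eqref{eq:koebe} are pairwise disjoint and lie in $K$.

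The function $u_\tau(w)-m_j\log|w-w_j|$ is subharmonic in $\C$. By \eqref{eq:newcell}, its value at $w_j$ is $\sigma h_j-m_j\log\rho_j(\tau)$. Consequently
$$\max_{|w-w_j|=3\rho_j(\tau)}g(w)\geq m_j\log3+\sigma h_j-\sigma\log3\geq\frac{m_j}2.$$
Lemma \ref{lem:sc} now shows that $\Psi(\tau)\leq2C(t,p)$, and \eqref{eq:PL} completes the proof.
\end{proof}

\section{Gluing cells and creating them}

\subsection{The critical exponent}

One configuration of cells can be glued into each cell of another at the cost of a fixed factor. This makes Proposition \ref{prop:finite} improve itself.

\begin{theorem}\label{thm:cells}
For $0\leq t\leq2$ and any pairwise disjoint cells of a potential,
$$\sum_j\rho_j^t\,m_j^{\Pi(t)}\leq2\cdot200^t.$$
\end{theorem}

\begin{proof}
For $t=0$ the sum is $\sum_jm_j\leq1$. Let $t>0$ and $p>\Pi(t)$. Take two potentials $u$ and $\tilde u$, with finite disjoint families of cells $\{U_j\}$ and $\{\tilde U_i\}$. Put
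$$v_0(\zeta)=\frac12\,\tilde u(100\zeta)+\log\frac3{100},\qquad
v(\zeta)=\begin{cases}v_0(\zeta),&|\zeta|\leq1/50,\\ \max(v_0(\zeta),\log|\zeta|),&|\zeta|>1/50.\end{cases}$$
For $|z|>1$ we have $\log(|z|-1)\leq\tilde u(z)\leq\log(|z|+1)$. It follows that $v_0>\log|\zeta|$ near the circle $|\zeta|=1/50$, and that $v_0<\log|\zeta|$ for $|\zeta|\geq1/2$. So $v$ is subharmonic and equals $\log|\zeta|$ for $|\zeta|\geq1/2$. Define
$$u^*=h_j+m_j\,v\circ\chi_j\quad\mbox{on each }U_j,\qquad u^*=u\quad\mbox{elsewhere}.$$
This function is subharmonic and agrees with $u$ outside a compact subset of $\bigcup_jU_j$. Hence it is a potential.

The domains $\chi_j^{-1}(\tilde U_i/100)$ are pairwise disjoint cells of $u^*$. Their masses are $m_j\tilde m_i/2$. By Koebe's distortion theorem, their radii are
$$\frac{\tilde\rho_i}{100}\,\bigl|(\chi_j^{-1})'(\tilde a_i/100)\bigr|\geq\frac{\rho_j\tilde\rho_i}{200}.$$
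Taking suprema over both configurations, we obtain
$$S(t,p)\geq2^{-p}\,200^{-t}\,S(t,p)^2.$$
Since $S(t,p)$ is finite, $S(t,p)\leq2^p\,200^t$. Now let $p$ decrease to $\Pi(t)\leq1$ in each finite sum.
\end{proof}

\subsection{The local step}

A Green function has no cells to begin with. We create them by rearranging its Riesz measure inside a family of disks, without changing the function outside.

\begin{lemma}\label{lem:disks}
Let $G\geq0$ be the sum of a potential and a constant, and let $\nu$ be its Riesz measure. Let $\Delta_j=D(a_j,r_j)$ be disks such that the $2\Delta_j$ are pairwise disjoint and contained in $\D$. Suppose that $\nu(\Delta_j)\geq m_j>0$, and that the mean of $G$ over $\partial(2\Delta_j)$ is at most $A_jm_j$, where $A_j\geq1$. Then
$$\sum_j\Bigl(\frac{r_j}{A_j}\Bigr)^t\,m_j^{\Pi(t)}\leq C,\qquad0\leq t\leq2,$$
with an absolute constant $C$.
\end{lemma}

\begin{proof}
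We may assume that the family is finite. For each $j$, replace the part of $\nu$ in $2\Delta_j$ by its balayage onto $\partial(2\Delta_j)$. This replaces $G$ in $2\Delta_j$ by the Poisson integral $P_j$ of its boundary values, and leaves it unchanged elsewhere. At points of $\Delta_j$ the Poisson kernel of $2\Delta_j$, taken with respect to normalized arc length, is at least $1/3$. So the swept measure dominates the uniform measure of mass $m_j/3$ on the circle. Move this uniform measure to the center $a_j$. We obtain a new probability measure on $\overline\D$, whose potential equals, up to an additive constant,
$$P_j(z)+\frac{m_j}3\log\frac{|z-a_j|}{2r_j}\qquad\mbox{in }2\Delta_j.$$

Since $P_j\geq0$ and $P_j(a_j)\leq A_jm_j$, we have $|\nabla P_j|\leq4A_jm_j/r_j$ in $\Delta_j$. Let $k_j$ be holomorphic in $2\Delta_j$, with $k_j(a_j)=0$ and $\Re k_j=3(P_j-P_j(a_j))/m_j$. Then $|k_j|\leq1/2$ on the closed disk of center $a_j$ and radius $\ell_j=r_j/(24A_j)$. The function
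$$\chi_j(z)=\frac2{\ell_j}\,(z-a_j)\,e^{k_j(z)}$$
has exactly one zero in this disk, and $|\chi_j|>1$ on its boundary. By Rouch\'e's theorem it maps a subdomain of the disk conformally onto $\D$. This subdomain is a cell of the new potential, of mass $m_j/3$ and radius $\ell_j/2$. These cells are disjoint, and Theorem \ref{thm:cells} applies.
\end{proof}

For harmonic measure, the factor $A_j$ is large when $\partial\Omega$ has small capacity near $\Delta_j$. In that case its Hausdorff content there is also small, and this gain outweighs the loss.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $s=\Psc(\alpha)$. By Theorem \ref{thm:makarov} we can choose $t\in[0,2]$ with $s=t+\alpha\Pi(t)$. Note that $1\leq s\leq2$. After a translation and a dilation by the factor $1/2$, we may assume that $\partial\Omega\subset\overline{D(0,1/2)}$. Each point of the image $E$ of $E_\alpha$ still satisfies $\omega(D(x,r))\geq r^\alpha$ for arbitrarily small $r$. Since $\omega$ is the equilibrium measure of $\partial\Omega$, the function
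$$G(z)=\int\log|z-y|\,d\omega(y)-\log\capa\partial\Omega$$
is nonnegative in $\C$, and vanishes on $\partial\Omega$ outside a polar set.

Fix $0<\ve<1/100$. For each $x\in E$ there is $r<\ve$ such that
\begin{equation}\label{eq:doubling}
\omega(D(x,r))\geq r^\alpha,\qquad\omega(D(x,20r))\leq20^{\alpha+1}\,\omega(D(x,r)).
\end{equation}
To see this, take $r_0<\ve^{\alpha+1}$ satisfying the first inequality, and let $r$ be the first of the radii $20^kr_0$, $k\geq0$, which satisfies the second. It exists because $\omega$ is finite. Then $1\geq\omega(D(x,r))\geq r^{\alpha+1}/r_0\geq r^\alpha$, and in particular $r<\ve$.

By the $5r$-covering theorem there are disks $\Delta_j=D(a_j,r_j)$, with $r_j<\ve$, which satisfy \eqref{eq:doubling} and are such that the $2\Delta_j$ are pairwise disjoint and the $10\Delta_j$ cover $E$. Put
$$m_j=\omega(\Delta_j),\qquad Y_j=\partial\Omega\cap\overline{10\Delta_j},\qquad\eta_j=\frac{H^s_\infty(Y_j)}{(20r_j)^s}\leq1.$$

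Consider an index with $\eta_j>0$. By Frostman's lemma there is a probability measure $\lambda$ on $Y_j$ such that $\lambda(D(y,\rho))\leq C\eta_j^{-1}(\rho/r_j)^s$ for all $y$ and $\rho$. The Green function $g_j$ of $20\Delta_j$ satisfies $g_j(x,y)\leq\log(40r_j/|x-y|)$. Therefore
$$\int g_j(x,y)\,d\lambda(x)\leq\int_0^{40r_j}\lambda(D(y,\rho))\,\frac{d\rho}\rho\leq C\log\frac e{\eta_j},\qquad y\in20\Delta_j.$$
The least harmonic majorant of $G$ in $20\Delta_j$ is
$$P=G+\int_{20\Delta_j}g_j(\cdot,y)\,d\omega(y).$$
The measure $\lambda$ has finite energy, so $G=0$ $\lambda$-almost everywhere. By Harnack's inequality and \eqref{eq:doubling},
$$P(a_j)\leq3\int P\,d\lambda\leq C\,\omega(20\Delta_j)\log\frac e{\eta_j}\leq A_jm_j,\qquad A_j=C(\alpha)\log\frac e{\eta_j}.$$
The mean of $G$ over $\partial(2\Delta_j)$ is at most $P(a_j)$. Thus Lemma \ref{lem:disks} applies to the disks with $\eta_j>0$. Since $\eta_jA_j^t\leq C(\alpha)$ and $r_j^s\leq r_j^t\,m_j^{\Pi(t)}$, it gives
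$$\sum_jH^s_\infty(Y_j)=20^s\sum_j\eta_j\,r_j^s\leq C(\alpha)\sum_{j:\,\eta_j>0}\Bigl(\frac{r_j}{A_j}\Bigr)^t\,m_j^{\Pi(t)}\leq C(\alpha).$$
The sets $Y_j$ cover $E$ and have diameter at most $20\ve$, so that $H^s_{20\ve}(Y_j)=H^s_\infty(Y_j)$. Hence $H^s_{20\ve}(E)\leq C(\alpha)$, and letting $\ve\to0$ we get the first assertion.

For the second, normalize an arbitrary domain as in the statement by a M\"obius transformation. If $\alpha'>\alpha$, then $\{\alpha_\omega\leq\alpha\}\subset E_{\alpha'}$. Therefore
$$\Phi(\alpha)\leq\Psc(\alpha')\leq t+\alpha'\,\Pi(t).$$
Letting $\alpha'\to\alpha$ gives $\Phi(\alpha)\leq\Psc(\alpha)$. The opposite inequality is trivial.
\end{proof}

\section{Integral means of the Riemann map}

The definition of $B(t)$ allows $I_t(\phi,r)$ to exceed $(1-r)^{-B(t)}$ by any factor which grows more slowly than all powers of $1/(1-r)$. The same is true of the estimate $|c_n|\lesssim n^{B(1)-1+\ve}$ for the coefficients of a bounded univalent function, where the exponent $B(1)-1$ cannot be lowered by the theorem of Carleson and Jones \cite{CJ92}. Lemma \ref{lem:disks} shows that no such factor occurs, although it says nothing about the value of $B(t)$.

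\begin{theorem}\label{thm:means}
There is an absolute constant $C$ such that, for every univalent map $\phi:\D\to\D$,
$$I_t(\phi,r)\leq C(1-r)^{-B(t)},\qquad0\leq t\leq2,\quad0<r<1.$$
In particular, if $\phi(z)=\sum c_nz^n$, then $|c_n|\leq Cn^{B(1)-1}$ for all $n\geq1$.
\end{theorem}

\begin{proof}
All constants in this proof are absolute. We may assume that $r\geq1/2$, since $|\phi'|\leq4/3$ on $D(0,1/2)$. Put $\delta=\log(1/r)$, $\Omega=\phi(\D)$, $w_0=\phi(0)$ and $d_0=\dist(w_0,\partial\Omega)$. Let $g=-\log|\phi^{-1}|$ in $\Omega$, and $g=0$ elsewhere. Koebe's theorems give $|\phi(z)-w_0|\leq4d_0|z|/(1-|z|)^2$, and hence
\begin{equation}\label{eq:green}
g(w)\leq2\Bigl(\frac{d_0}{|w-w_0|}\Bigr)^{1/2}.
\end{equation}
The function $v=\max(g-\delta,0)$ is subharmonic in $\C\setminus\{w_0\}$. Its Riesz measure $\nu$ is the image under $\phi$ of normalized arc length on $|z|=r$.

Take equally spaced points $z_j$ on this circle, with spacing comparable to $\delta$. Put $a_j=\phi(z_j)$, $r_j=c\,\delta\,|\phi'(z_j)|$ and $\Delta_j=D(a_j,r_j)$. If $c$ is small enough, the distortion theorems show that the disks $2\Delta_j$ are pairwise disjoint, that $v\lesssim\delta$ on $2\Delta_j$, and that $\nu(\Delta_j)\gtrsim\delta$. They also give
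$$|a_j-w_0|\geq\frac{d_0}5,\qquad r_j\leq\frac{|a_j-w_0|}{100},\qquad I_t(\phi,r)\approx\delta^{1-t}\sum_jr_j^t.$$

Each $a_j$ lies in an annulus $\{R\leq|w-w_0|<2R\}$, where $R$ is a power of $2$ and $d_0/10\leq R\leq2$. Cover this annulus by a bounded number of disks $D(y,R/8)$ centered in it. If $a_j$ belongs to the annulus and to $D(y,R/8)$, then $2\Delta_j\subset D(y,R/4)$. By \eqref{eq:green}, on $D(y,R/2)$ we have $v\leq M:=3(d_0/R)^{1/2}$. Define
$$G(z)=\max\Bigl(\frac{v(y+Rz/2)}{2M},\ \log|2z|\Bigr)\ \mbox{ in }\D,\qquad G(z)=\log|2z|\ \mbox{ outside }\D.$$
Since $\log2>1/2$, we have $G=\log|2z|$ near the unit circle. So $G\geq0$ and $G-\log2$ is a potential. On $D(0,1/2)$ the maximum equals its first entry. We apply Lemma \ref{lem:disks} to the rescaled disks, with $m_j\approx\delta/M$ and $A_j\approx1$, and sum over the centers $y$. The result is
$$\delta^{\Pi(t)}\sum_{R\leq|a_j-w_0|<2R}r_j^t\lesssim R^t\,\Bigl(\frac{d_0}R\Bigr)^{\Pi(t)/2}.$$
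Here $R\leq2$ and $d_0/R\leq10$, and by \eqref{eq:Pi} one of the numbers $t$ and $\Pi(t)$ is at least $1/2$. So the right-hand sides have a bounded sum over $R$. We conclude that
$$I_t(\phi,r)\lesssim\delta^{1-t-\Pi(t)}=\delta^{-B(t)}.$$
The coefficient bound follows from $2\pi n|c_n|r^{n-1}\leq I_1(\phi,r)$ with $r=1-1/(2n)$.
\end{proof}

\end{document}
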